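# Finitely presented solvable groups are not quasi-isometrically rigid

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

By Gromov's theorem on groups of polynomial growth [Gro], a finitely generated group quasi-isometric to a nilpotent group is virtually nilpotent.

Much work has gone into finding how far this phenomenon extends among solvable groups. Dyubina (Erschler) [Dy] showed that a solvable group can be quasi-isometric to a group that is not virtually solvable, but her examples have no finite presentation. For finitely presented groups the evidence has pointed the other way. Farb and Mosher [FM1] proved rigidity for the finitely presented, nonpolycyclic, abelian-by-cyclic groups. Eskin, Fisher and Whyte [EFW] and Peng [Pe] proved it for many polycyclic groups, and a recent preprint [O] treats all polycyclic groups. Farb and Mosher asked whether the whole class of finitely presented solvable groups is quasi-isometrically rigid [FM2, §2].

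We show that it is not. The proof passes from geometry to permutation groups, and from there to automorphisms of fields.

### 1.1. Statement of results

**Theorem 1.1 (Failure of rigidity).** *There are finitely presented groups $\Gamma,\Gamma'$ such that $\Gamma$ is solvable, $\Gamma'$ is not virtually solvable, and the two groups have isomorphic Cayley graphs for suitable finite generating sets.*

Virtual solvability is unaffected by finite kernels and by finite index, so $\Gamma'$ is not even weakly commensurable to a solvable group. Almost all of the work lies in the next theorem.

**Theorem 1.2 (A doubly transitive solvable group).** *There are an infinite field $K$ and a solvable group $H$ of automorphisms of $K$ such that the group*
$$G=K\rtimes(K^*\rtimes H)=\{\,x\mapsto \lambda\,g(x)+\mu \mid \lambda\in K^*,\ \mu\in K,\ g\in H\,\}$$
*is finitely presented. Thus $G$ is an infinite, finitely presented, solvable, $2$-transitive permutation group. Its derived length is at most $6$, and its point stabilizers are finitely presented.*

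The groups of Theorem 1.1 are the permutational wreath products $(\mathbf Z/60)\wr_K G$ and $\mathrm{Alt}(5)\wr_K G$. Other wreath products show that rigidity cannot be restored by allowing infinite torsion kernels.

**Theorem 1.3 (One quasi-isometry class).** *There is a finitely presented solvable group which is quasi-isometric*

1. *for each $n$, to a finitely presented solvable group with no finite-index subgroup of derived length at most $n$;*
2. *to a finitely presented group which is not virtually solvable and has no nontrivial normal torsion subgroup.*

**Remark.** The route from Theorem 1.2 to Theorem 1.1 is not new. It is Dyubina's argument applied to the finitely presented wreath products of Cornulier [Cor], who raised the problem of finding finitely presented groups with suitable actions. The new point is that the acting group can be solvable.

### 1.2. Outline of proofs

**§3: The group $H$.** We build a finitely presented solvable group $Q$ with an expanding endomorphism, induced by Frobenius, and let $H$ be the ascending HNN extension, with stable letter $t$. The finite presentation is obtained in the spirit of Baumslag [Ba] and Bieri–Strebel [BS].

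**§4: Affine recursions.** Any recursively enumerable list of module relations is encoded in finitely many recursions for one sequence. This adapts Conway's simulation of counter machines [Con]. Such machines were first built into finitely presented solvable groups by Kharlampovich [Kh].

**§5: The field $K$.** The field is the union of the translates $t^{-n}K_1$ of a subfield $K_1$. All elements of $K_1\times K_1^*$ are listed as commutators with a single element, a device going back to [NN]. Since $K_1$ contains a copy of that element, the definition of the action refers to itself. Expansion makes the definition terminate. Kleene's recursion theorem makes it consistent, much as for the self-simulating tilings of [DRS].

**§6: Finding the relations.** Finitely many relations force the recursions of §4, hence all relations over $K_1$. Conjugation by $t$ supplies the rest, as in [Gri].

Theorems 1.1 and 1.3 are deduced in §7, and §8 lists some questions.

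## 2. Preliminaries

We write $[g,h]=ghg^{-1}h^{-1}$ and ${}^gh=ghg^{-1}$, and $\mathbf N$ includes $0$. For an injective endomorphism $\phi$ of a group $E$, let $E*_\phi=\langle E,t\mid {}^tg=\phi(g),\ g\in E\rangle$.

**Lemma 2.1.** *Suppose $\phi=\beta\alpha$ for homomorphisms $\alpha\colon E\to P$ and $\beta\colon P\to E$, with $P$ finitely presented. Then $E*_\phi$ is finitely presented.*

*Proof.* The group $\langle P,t\mid {}^tp=\alpha\beta(p),\ p\in P\rangle$ is finitely presented. The maps $\alpha,\beta$ extend to homomorphisms between it and $E*_\phi$ which fix $t$. Both composites are conjugation by $t$, so both maps are isomorphisms. ∎

Put $\Lambda=\mathbf F_2\times\mathbf Z[\frac12]$. For a perfect field $k$ of characteristic $2$, let
$$M(k)=k\times k^*,$$
written additively. This is a $\Lambda$-module, and field embeddings induce $\Lambda$-linear maps.

A *counter machine* has finitely many counters, each holding a natural number, and finitely many states, among them an initial state and a halting state. Each nonhalting state carries one of two instructions: "add one to this counter and go to $q'$", or "if this counter is positive, subtract one and go to $q'$, otherwise go to $q''$". We use two standard facts about recursively enumerable (r.e.) sets.

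* (Minsky [Mi].) From an index of an r.e. subset of $\mathbf N^3$ one can compute a counter machine with the following property. Started with $m_1,m_2,m_3$ in its first three counters and anything in the others, it halts exactly when $(m_1,m_2,m_3)$ lies in the set, and these three counters then hold $m_1,m_2,m_3$ again. (The machine clears the other counters and works on a copy of its input.)
* (Kleene's recursion theorem [Ro, §11.2].) For every total computable function $\Phi$ there is an $e$ such that $e$ and $\Phi(e)$ are indices of the same r.e. set.

## 3. The group $H$

### 3.1. The groups $\mathcal F(V)$

Let $V$ be an $\mathbf F_2$-vector space, and write $\epsilon^r$, $r\in V$, for the basis of the group ring $\mathbf Z[\frac12][V]$. Set
$$\{r,r'\}=\tfrac12\bigl(1+\epsilon^r+\epsilon^{r'}-\epsilon^{r+r'}\bigr).$$
For a linear form $\omega$ on $V$, the character $\epsilon^r\mapsto(-1)^{\omega(r)}$ sends $\{r,r'\}$ to $(-1)^{\omega(r)\omega(r')}$. Hence $\{r,r'\}$ is a unit, it is symmetric and bimultiplicative, and $\{r,r\}=\epsilon^r$. Define
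$$A(V)=V\oplus\mathbf Z[\tfrac12][V],\qquad U(V)=\mathrm{Sym}^2V\times\langle d\rangle,\qquad \mathcal F(V)=A(V)\rtimes U(V),$$
where $d$ has infinite order. The group $U(V)$ acts trivially on the summand $V$. On the group ring, the symmetric product $r\odot r'$ multiplies by $\{r,r'\}$, and $d$ multiplies by $2$. Note that $r\mapsto r\odot r$ is additive.

The functor $\mathcal F$ preserves injections and directed unions. If $V$ is finite then $\mathcal F(V)$ is virtually an ascending HNN extension of $\mathbf Z^{|V|}$, so it is finitely presented.

**Lemma 3.1 (Four basis vectors suffice).** *Let $r_1,\dots,r_n$ be a basis of $V$, and let $V_I$ be the span of $\{r_i\mid i\in I\}$. Any family of homomorphisms from the groups $\mathcal F(V_I)$, $|I|\le4$, to a fixed group, compatible with inclusions, extends uniquely to $\mathcal F(V)$.*

*Proof.* Let $\widetilde F$ be the colimit of these groups. We show that $\widetilde F\to\mathcal F(V)$ is an isomorphism.

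The group $\widetilde F$ is generated by the $r_i$, the $r_i\odot r_j$, $d$, and the elements $a(\lambda)=\lambda\epsilon^0$ for $\lambda\in\mathbf Z[\frac12]$. The $r_i$ generate a central copy of $V$, while the $r_i\odot r_j$ and $d$ generate a copy of $U(V)$. Let $a(\lambda,r)$ be the conjugate of $a(\lambda)$ by $r\odot r$, and let $N$ be generated by all these elements. The formula for $\{r_i,r_j\}$ shows that $N$ is normal. It suffices to prove that $N$ is abelian, for then $N$ maps isomorphically to $\mathbf Z[\frac12][V]$, and $\widetilde F=V\cdot N\cdot U(V)$.

Fix $i$. Put $a^\pm(\lambda)=\lambda(1\pm\epsilon^{r_i})/2$, let $a^\pm(\lambda,r)$ be its conjugate by $r\odot r$, and let $N^\pm\le N$ be generated by these conjugates. We have $a(\lambda,r)=a^+(\lambda,r)a^-(\lambda,r)$.

Conjugation by $r_i\odot r'$ fixes $a^+(\lambda,r)$ and sends $a^-(\lambda,r)$ to $a^-(\lambda,r+r')$. For $r=0$ and $r'=r_j$ this holds in $\mathcal F(V_{\{i,j\}})$, and the general case follows because $U(V)$ is abelian. Conjugating the relation $[a^+(\lambda),a^-(\mu)]=1$, we see that $N^+$ commutes with $N^-$.

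Suppose that, for some $r$, we have $[a(\lambda),a(\mu,r)]=1$ for all $\lambda,\mu$. Then
$$\zeta(\lambda,\mu):=[a^-(\lambda),a^-(\mu,r)]=[a^+(\lambda),a^+(\mu,r)]^{-1}$$
lies in $N^+\cap N^-$, which is central in $N$. So $\zeta$ is bimultiplicative and depends only on $\lambda\mu$. Conjugation by $r_i\odot r$ fixes $\zeta(\lambda,\mu)$, but also sends it to $\zeta(\mu,\lambda)^{-1}$. Thus $\zeta(2\lambda,\mu)=\zeta(\lambda,\mu)^2=1$, and $\zeta$ is trivial.

Since $a(\mu,r+r_i)=a^+(\mu,r)a^-(-\mu,r)$, our supposition now holds for $r+r_i$. It holds for $r=0$, and $i$ was arbitrary, so it holds for all $r$. Hence $N$ is abelian. ∎

### 3.2. A finite presentation

Let $\tau=s^4+s$ and $R=\mathbf F_4[s,\tau^{-1}]$. Let $T\cong\mathbf Z^4$ be the group generated by the units $s+\alpha$, $\alpha\in\mathbf F_4$, whose product is $\tau$. It acts on $R$ by multiplication, and hence on $\mathcal F(R)$.

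**Proposition 3.2.** *The group $\mathcal F(R)\rtimes T$ is finitely presented.*

*Proof.* Consider the divisors $\Delta$ supported on the five points of $\mathbf P^1(\mathbf F_4)$. The ring $R$ is the union of the Riemann–Roch spaces $L(\Delta)$, and $\dim_{\mathbf F_4}L(\Delta)=\deg\Delta+1$ when $\deg\Delta\ge-1$. The group $T$ acts simply transitively on the divisors of each degree.

Let $\widetilde F$ be the colimit, under inclusions, of the groups $\mathcal F(L(\Delta))$ with $\deg\Delta\in\{2,3\}$. There are finitely many $T$-orbits of these finitely presented groups and of inclusions between them, so $\widetilde F\rtimes T$ is finitely presented. We shall extend the given maps to a compatible family $\mathcal F(L(\Delta))\to\widetilde F$, for all $\Delta$ of degree at least $2$. The union of this family is an inverse of $\widetilde F\to\mathcal F(R)$.

We use induction on the degree. If $\deg\Delta\ge4$, counting dimensions shows that
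$$L(\Delta)\to\bigoplus_{x\in\mathbf P^1(\mathbf F_4)}L(\Delta)/L(\Delta-x)$$
is onto. So $V=L(\Delta)$ has an $\mathbf F_2$-basis such that each $L(\Delta-x)$ is spanned by basis vectors, and each basis vector lies outside at most one of these five subspaces. Every $V_I$ with $|I|\le4$ then lies in some $L(\Delta-x)$. The resulting map on $\mathcal F(V_I)$ does not depend on $x$, because $L(\Delta-x)\cap L(\Delta-x')=L(\Delta-x-x')$ for $x\ne x'$.

Lemma 3.1 extends these maps to $\mathcal F(V)$. By its uniqueness clause, the extension agrees with the given map on each $\mathcal F(L(\Delta-x))$. ∎

### 3.3. Frobenius and heights

Let $Q=Q^1\times Q^2$ be the product of two copies of $\mathcal F(R)\rtimes T$. The map $r\mapsto r^4$ induces an injective endomorphism $\phi$ of $Q$. Define
$$H=Q*_\phi,\qquad \bar Q=(U(R)\rtimes T)^2,\qquad \bar H=\bar Q*_\phi,\qquad A=A(R_\infty)^2,$$
where $R_\infty$ is the perfect closure of $R$. Then $H=A\rtimes\bar H$ is finitely presented and solvable of derived length at most $4$. We write the $\Lambda$-module $A$ additively, and $ga$ for the action of $g\in\bar H$ on $a\in A$. All operations in these groups are computable.

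The elements $s^\gamma\tau^{4m}$, with $\gamma\in\mathbf Z[\frac12]\cap[0,16)$ and $m\in\mathbf Z$, form an $\mathbf F_4$-basis of $R_\infty$. Those with $\gamma\in\mathbf Z$ span $R$, and those with $\gamma\in4\mathbf Z$ span $\phi(R)$. Fix an $\mathbf F_2$-basis of $\mathbf F_4$ containing $1$. The *basic elements* of each factor of $A$ are the resulting $\mathbf F_2$-basis vectors of $R_\infty$, together with the $\epsilon^r$.

The submodules $A_0=A(R)^2$ and $A_1=tA_0$ are spanned by basic elements. Let $B_n$ be spanned by the basic elements outside $A_n$. The part of $B_0$ in each copy of $R_\infty$ is $\sum_{\gamma\notin\mathbf Z}s^\gamma R$, and we have
$$A=A_0\oplus B_0=A_1\oplus B_1,\qquad B_0\subset B_1=tB_0,\qquad \bar QB_0=B_0. \tag{3.1}$$
Let $\pi\colon A\to A_1$ be the projection with kernel $B_1$. It commutes with $\phi(\bar Q)$.

In the $j$-th factor, $j=1,2$, put
$$\theta_j=\tau^4\in\phi(T),\qquad u_j(m)=\bigl(s\tau^{4m},\epsilon^{s\tau^{4m}}\bigr),\qquad v_j(m)=\bigl(s^2\tau^{4m},\epsilon^{s^2\tau^{4m}}\bigr).$$
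The $u_j(m)$ and $v_j(m)$ lie in $A_0\cap B_1$. The element $\theta_j$ permutes the basic elements, and raises $m$ by one in its own factor. Each $a\in A$ has a coefficient $\langle a,u_j(m)\rangle\in\Lambda$, namely the pair of its coefficients at the two basic elements making up $u_j(m)$. We define $\langle a,v_j(m)\rangle$ in the same way.

The *height* of $r\in R_\infty$ is
$$h(r)=\max\bigl\{0,\ -\tfrac14\operatorname{ord}_\infty r,\ -\operatorname{ord}_\alpha r\ \ (\alpha\in\mathbf F_4)\bigr\}.$$
For $a\in A$, let $h(a)$ be the largest height among its two components in $R_\infty$ and the $r$ for which $\epsilon^r$ occurs in $a$.

**Lemma 3.3 (Heights).**

1. *The elements of height at most $N$ form a $\Lambda$-submodule of $A$, and $h(t^{-1}a)=h(a)/4$.*
2. *For $g\in\bar Q$ one can compute a number $|g|\ge 0$ such that $h(g^{-1}a)\le h(a)+|g|$ for all $a$. For $g=\theta_1^{m_1}\theta_2^{m_2}$ one may take $4\max|m_j|$.*
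3. *Every basic element occurring in $a$ has height at most $h(a)+4$. If $\langle a,u_j(m)\rangle$ or $\langle a,v_j(m)\rangle$ is nonzero, then $4|m|\le h(a)+4$.*

*Proof.* On $R_\infty$ we have $h(r+r')\le\max\{h(r),h(r')\}$, $h(rr')\le h(r)+h(r')$, $h(r^4)=4h(r)$ and $h(\tau^{\pm1})=1$. These give (1) and (2).

If $h(r)\le4n$ with $n\in\mathbf N$, then $\tau^{4n}r$ is a combination of powers of $s$ with exponents in $[0,32n]$. Division by powers of $\tau^4$ expresses it through the $s^\gamma\tau^{4m}$ with $m\ge0$ and $\gamma+16m\le32n$. So the basic elements occurring in $r$ have height at most $4n$. Finally, $s\tau^{4m}$ and $s^2\tau^{4m}$ have height at least $4|m|$. This gives (3). ∎

We fix a finite generating set $S$ of $\phi(Q)=A_1\rtimes\phi(\bar Q)$ containing the identity. We require each element of $S$ to lie in $Q^1$ or $Q^2$, and also in $A_1$ or $\phi(\bar Q)$.

## 4. Affine recursions

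In this section $M$ is any group, written additively though possibly nonabelian, on which each $g\in S$ acts by an endomorphism, the identity acting trivially. An *affine recursion* for a sequence $f\colon\mathbf Z\to M$ is a condition
$$g\cdot f(kn+l)=\sum_{l'\in I}f(k'n+l')\qquad\text{for all } n\in\mathbf Z, \tag{4.1}$$
where $g\in S$, the integers $k,k'$ are positive, $l\in\mathbf Z$, and $I$ is a list of one or two integers.

Given $D\subset S\times\mathbf N^3$, a map $\nu\colon\mathbf N\to M$ *satisfies $D$* if $g\cdot\nu(m_1)=\nu(m_2)+\nu(m_3)$ for all $(g,m_1,m_2,m_3)\in D$.

**Proposition 4.1 (Finitely many recursions suffice).** *From an index of an r.e. set $D\subset S\times\mathbf N^3$ one can compute a finite system $\Sigma$ of affine recursions, and total computable maps $o\colon\mathbf Z\to\mathbf N$ and $\kappa\colon\mathbf N\to\mathbf Z$ with $o\kappa=\mathrm{Id}$, such that for every $M$:*

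1. *if $\nu$ satisfies $D$ and $\nu(0)=0$, then $\nu o$ solves $\Sigma$;*
2. *if $f$ solves $\Sigma$, then $f\kappa$ satisfies $D$.*

*Proof.* For each $g\in S$ take a counter machine, as in §2, for the triples with $(g,m_1,m_2,m_3)\in D$. Name its first three counters by the primes $p_1=2$, $p_2=3$, $p_3=5$, and the others by distinct primes greater than $7$. A nonzero integer $m$ gives counter $p$ the value $\operatorname{ord}_pm$. The number $\operatorname{ord}_7m$ will limit the running time.

A *label* is either the symbol $*$ or a triple $(g,q,i)$, where $q$ is a state of the machine for $g$ and $i\in\{1,2,3\}$. Number the labels $0,\dots,L-1$, and write $(\ell;m)$ for the integer $Lm+\ell$. We use $\sim$ for a recursion which equates two values of $f$ for all $n$. The system $\Sigma$ consists of $f(n)=f(n)$ and the following.

* **(a)** If $q$ adds one to counter $p$ and goes to $q'$, then $(g,q,i;7n)\sim(g,q',i;pn)$.
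* **(b)** If $q$ tests counter $p$, with successors $q',q''$, then $(g,q,i;7pn)\sim(g,q',i;n)$, and $(g,q,i;7(pn+r))\sim(g,q'',i;pn+r)$ for $0<r<p$.
* **(c)** If $q$ is the halting state, then $(g,q,i;pn)\sim(g,q,i;n)$ for each prime $p\ne p_i$ in use, including $7$. Also $(g,q,i;30n+r)\sim(*;30n+r)$ for each $0<r<30$ prime to $30/p_i$.
* **(d)** $(*;2n)\sim(*;3n)$ and $(*;2n)\sim(*;5n)$.
* **(e)** If $q$ is the initial state, then $g\cdot f(g,q,1;n)=f(g,q,2;n)+f(g,q,3;n)$.

Put $\kappa(m)=(*;2^m)$ and $o(\ell;0)=0$. For $m\ne0$ put $o(*;m)=\operatorname{ord}_2m+\operatorname{ord}_3m+\operatorname{ord}_5m$. To define $o(g,q,i;m)$, run the machine for $g$ from state $q$, with counters given by $m$, for at most $\operatorname{ord}_7m$ steps. If it has halted, the value is the content of counter $p_i$. Otherwise the value is $0$.

The function $o$ agrees on the two sides of (a)–(d). At the three arguments in (e), its values either all vanish or form a triple accepted by the machine. This proves (1).

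Now suppose the machine for $g$ accepts $(m_1,m_2,m_3)$ in $N$ steps, starting with its other counters empty. Take $n=2^{m_1}3^{m_2}5^{m_3}7^N$ in (e). Rules (a)–(d) connect the $i$-th argument to $\kappa(m_i)$. This proves (2). ∎

## 5. The field $K$

Fix an index $e$ of an r.e. set $D\subset S\times\mathbf N^3$, and let $\Sigma,o,\kappa$ be given by Proposition 4.1. The index is arbitrary until Step 3 of §5.3, and every construction up to that point is effective in $e$. Throughout, $\{j,j'\}=\{1,2\}$.

### 5.1. The variables

We want elements $x_1,x_2\in M(K)$ with $u_j(m)x_j=x_j+f(m)$, where $f$ solves $\Sigma$. Each recursion will amount to the statement that a certain element $z$ is fixed by all the elements $\theta^nw$ of $A$. We call such a triple $(z,w,\theta)$ a *test*. There are finitely many tests, of two kinds; for now $z$ is a formal expression.

* **(T1)** For each $j$ and each $g\in S\cap Q^{j'}$:
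$$z=gx_j,\qquad w=u_{j'}(0),\qquad\theta=\theta_1\theta_2.$$
* **(T2)** For each $j$ and each recursion (4.1) in $\Sigma$ with $g\in Q^{j'}$:
$$z=-gx_j+x_{j'},\qquad w=u_j(l)+\sum_{l'\in I}u_{j'}(l'),\qquad\theta=\theta_j^{k}\theta_{j'}^{k'}.$$

Given a test, let $u$ be the first term of $w$. Let $v$ be $v_1(0)$ or $v_2(0)$, chosen in a factor where $\theta$ has its largest exponent.

A *type* is $1$, $2$, or a test. To each type $i$ we attach a group $\Theta_i$ and a decomposition $b=b'+b''$ of the elements $b\in A$. For $i=1,2$, let $\Theta_i$ be trivial and $b''=\pi b$. For a test, let $\Theta_i=\langle\theta\rangle$ and
$$b'=b_0+\sum_n\langle b,\theta^nu\rangle\,\theta^nw+\sum_n\langle b,\theta^nv\rangle\,\theta^nv, \tag{5.1}$$
where $b_0$ is the $B_0$-component of $b$. In every case $b\mapsto b'$ is a $\Lambda$-linear idempotent commuting with $\Theta_i$. Its image contains $B_0$ and lies in $B_1$.

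A *variable* is a symbol $[g,\rho]_i$, where $g\in\bar H$ and $\rho=\rho''\in A$, subject to $[g\theta,\rho]_i=[g,\theta\rho]_i$ for $\theta\in\Theta_i$. Take two indeterminates $X^+,X^\times$ for each variable $X$, and let $K$ be the perfect closure of the field of rational functions over $\mathbf F_2$ in all of them. We identify $X$ with $(X^+,X^\times)\in M(K)$. The *variables of* an element of $M(K)$ are those on which it actually depends.

The group $\bar H$ acts on $K$ by $g_1[g,\rho]_i=[g_1g,\rho]_i$. Put $x_i=[1,0]_i$. For $g\in S\cap A_1$, let $gx_j$ mean $[1,g]_j$. Each $z$ is now an element of $M(K)$.

Let $K_0$ be the perfect subfield generated by the variables $[qt^n,\rho]_i$ with $q\in\bar Q$ and $n\ge0$. The elements $qt^n$ form a monoid, which preserves $K_0$. We have
$$K_1:=tK_0\subset K_0,\qquad K=\bigcup_{n\ge0}t^{-n}K_0.$$
For each variable $X$ of $K_1$, fix an expression $X=[tqt^n,\rho]_i$, say the first found by a search, and put $\|X\|=|q|+h(\rho)$. For $y\in M(K_1)$, let $\|y\|$ be the largest value of $\|X\|$ on the variables of $y$, or $0$ if there are none.

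### 5.2. A slow enumeration

Given an integer $C\ge1$ and $N\in\mathbf N$, let $A[N]$ be the $\Lambda$-module of all $a\in A$ such that
$$h(\pi a)\le2N+C,\qquad\langle a,u_j(m)\rangle=0\ \text{ for } j=1,2 \text{ and } |m|>C(N+1).$$

**Lemma 5.1.** *One can compute $C$ so that the following hold for every $N$.*

1. *$A[N]$ contains $S\cap A_1$ and every element of height at most $N$.*
2. *Let $(z,w,\theta)$ be a test, let $h(a),h(b)\le N$, and suppose $\langle b,\theta^nv\rangle\ne0$. Then $A[N]$ contains $g^{-1}\theta^{-n}a'$ and $g^{-1}\theta^{-n}a''$ for all $g\in S\cap\bar H$.*

*Proof.* We use Lemma 3.3 throughout. Part (1) follows from it directly.

In (2), let $k$ be the largest exponent in $\theta$. By the choice of $v$ we have $4k|n|\le N+4$, so $\theta^{-n}$ raises heights by at most $N+4$. Now $\pi a'=0$ and $\pi a''=\pi a$, and $\pi$ commutes with $g$ and $\theta$. So the images under $\pi$ of our two elements have height at most $2N+8+|g|$.

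The indices with nonzero coefficient in formula (5.1) for $a'$ are bounded by a linear function of $N$. Hence the two elements themselves have height at most $C'(N+1)$, with $C'$ computable from the tests. This gives the required bound on $|m|$. ∎

Fix such a $C$. Enumerate $M(K_1)$ as $y_1,y_2,\dots$, and put $N_n=2\|y_n\|+C+2$. Compute integers $0<m_1<m_2<\cdots$ such that $m_n>o(m)$ whenever $|m|\le C(N_n+1)$. Define a surjection $\nu\colon\mathbf N\to M(K_1)$ by $\nu(m_n)=y_n$, with $\nu=0$ elsewhere. Set
$$f=\nu o\colon\mathbf Z\to M(K_1).$$
Since $f\kappa=\nu$, the map $f$ is onto. Call an element of $M(K_1)$ *$N$-small* if it is a $\Lambda$-combination of the $f(m)$ with $|m|\le C(N+1)$.

**Lemma 5.2 (Contraction).** *Let $[g,\rho]_i$ be a variable of an $N$-small element, in its fixed expression, and let $a\in A[N]$. Then $\rho$ and $g^{-1}\pi a$ have height at most $N-1$.*

*Proof.* The variable belongs to some $f(m)$ with $o(m)=m_n$ and $|m|\le C(N+1)$. The choice of $m_n$ forces $N>N_n$, so $|q|+h(\rho)\le(N-C-2)/2$, where $q$ is the $\bar Q$-factor in the fixed expression of $g$. By Lemma 3.3,
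$$h(g^{-1}\pi a)\le\frac{2N+C}{4}+|q|\le N-1.\qquad∎$$

### 5.3. The action

For each type define $c_i\colon A\to M(K_0)$ by
$$c_j(b)=\sum_m\langle b,u_j(m)\rangle f(m)\quad(j=1,2),\qquad c_i(b)=\sum_n\langle b,\theta^nv\rangle\,\theta^nz\quad(i\text{ a test}).$$
The map $c_i$ is $\Lambda$-linear and $\Theta_i$-equivariant. It vanishes on $B_0$ and satisfies $c_i(b)=c_i(b')$. If $b\in A[N]$, then $c_1(b)$ and $c_2(b)$ are $N$-small.

We want $[g,\rho]_i$ to be the translate of $x_i$ by $\rho$ and then by $g$, and we want $b'$ to send $x_i$ to $x_i+c_i(b)$. This dictates the following formula for the action $\sigma_a$ of $a\in A$:
$$\sigma_a[g,\rho]_i=[g,b'']_i+\sigma_{gb''}\bigl(g\,c_i(b)\bigr),\qquad\text{where } b=\rho+g^{-1}a. \tag{5.2}$$
The variable $[g,b'']_i$ and the elements $gb''$ and $gc_i(b)$ do not depend on how $[g,\rho]_i$ is written. We show in four steps that, for a suitable $e$, this formula defines an action.

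**Step 1. The definition terminates.** Say that the pair $(a,[g,\rho]_i)$ *calls* the pairs $(gb'',Y)$, where $Y$ runs over the variables of $gc_i(b)$. A pair *terminates* if no infinite chain of calls begins there. Calling is $\bar H$-equivariant, and the calls of $(a,[g,\rho]_i)$ are the $g$-translates of those of $(b,x_i)$. So it suffices to prove, by induction on $N$, that $(b,x_i)$ terminates when $h(b)\le N$. The statement for $N=-1$ is vacuous.

For $j=1,2$ and any $b\in A[N]$, the pair $(b,x_j)$ calls pairs $(\pi b,[g,\rho]_i)$ with $h(\rho+g^{-1}\pi b)\le N-1$, by Lemma 5.2. These terminate by induction, so $(b,x_j)$ does too.

If $i$ is a test and $h(b)\le N$, then $(b,x_i)$ calls pairs $(b'',\theta^n[g,\rho]_j)$, where $[g,\rho]_j$ is a variable of $z$ and $\langle b,\theta^nv\rangle\ne0$. Lemma 5.1 gives $\rho+g^{-1}\theta^{-n}b''\in A[N]$, so these terminate by the previous paragraph.

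**Step 2. Each $\sigma_a$ is a field embedding.** Let $\ell(g)$ be the exponent sum of $t$ in $g$. Give $[g,\rho]_i$ the *rank* $2\ell(g)$ if $i$ is a test, and $2\ell(g)+1$ otherwise. Every call raises the rank. For fixed $a$, the map $[g,\rho]_i\mapsto[g,b'']_i$ is a rank-preserving permutation of the variables. Denote it by $X\mapsto X^a$.

We claim, by induction along calls, that $\sigma_aX$ is defined and that $\sigma_aX-X^a$ has only variables of rank greater than that of $X$. Suppose this is known for some $a$ and distinct variables $X_1,\dots,X_n$, listed by nondecreasing rank. Then $X_1^a$ occurs neither in $\sigma_aX_1-X_1^a$ nor in $\sigma_aX_2,\dots,\sigma_aX_n$. By induction on $n$, the $2n$ coordinates of the images are algebraically independent. Substitution therefore defines $\sigma_a$ on the perfect field generated by $X_1,\dots,X_n$. Applied to the calls of a pair, this shows that the last term of (5.2) makes sense and has only variables of higher rank. The claim follows.

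Thus each $\sigma_a$ is an embedding $K\to K$. Each pair makes finitely many calls, so $\sigma_a$ is computable, uniformly in $a$ and $e$. Formula (5.2) and the same induction give
$$\sigma_0=\mathrm{Id},\qquad g\sigma_ag^{-1}=\sigma_{ga}\ \ (g\in\bar H),\qquad\sigma_aK_0\subset K_0,\qquad\sigma_aK_1\subset K_1.$$
Moreover,
$$\sigma_a=\sigma_{\pi a}\quad\text{on }K_1. \tag{5.3}$$
Indeed, $g^{-1}B_1\subset B_0$ for $g=tqt^n$ by (3.1), and changing $b$ by an element of $B_0$ changes neither $b''$ nor $c_i(b)$.

**Step 3. Choosing the index.** For $g\in S\cap\bar H$ write $\sigma_g$ for the action of $g$. Then every $g\in S$ gives an endomorphism $\sigma_g$ of $M(K_1)$. The set
$$D^*=\{(g,m_1,m_2,m_3)\mid\sigma_g\nu(m_1)=\nu(m_2)+\nu(m_3)\}$$
is r.e., with an index that is a total computable function of $e$. By the recursion theorem we can choose $e$ so that $D=D^*$. We fix this $e$ from now on. By Proposition 4.1(1), $f$ solves $\Sigma$.

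**Step 4. The group law.** We prove by induction on $N$ that
$$\sigma_a\sigma_bx_i=\sigma_{a+b}x_i \tag{5.4}$$
for all types $i$ and all $a,b$ of height at most $N$. Since $\sigma_b[g,\rho]_i=g\,\sigma_{\rho+g^{-1}b}x_i$, equation (5.4) for the pair $(g^{-1}a,\ \rho+g^{-1}b)$ says that $\sigma_a\sigma_b=\sigma_{a+b}$ on the variable $[g,\rho]_i$. The induction hypothesis, Lemma 5.2 and (5.3) therefore give
$$\sigma_a\sigma_by=\sigma_{a+b}y\qquad\text{for } a,b\in A[N]\text{ and $N$-small } y. \tag{5.5}$$
By (5.2),
$$\sigma_a\sigma_bx_i=[1,a''+b'']_i+\sigma_{a''+b''}c_i(a)+\sigma_a\sigma_{b''}c_i(b),$$
so (5.4) is equivalent to
$$\sigma_a\sigma_{b''}c_i(b)=\sigma_{a''+b''}c_i(b). \tag{5.6}$$
For $i=1,2$ this follows from (5.5) and (5.3), and it does so for all $a,b\in A[N]$.

Now let $i$ be a test and $h(a),h(b)\le N$. Fix $n$ with $\langle b,\theta^nv\rangle\ne0$, and put $\alpha=\theta^{-n}a$, $\beta=\theta^{-n}b$ and $\gamma=\alpha''+\beta''$. By linearity and equivariance, (5.6) will follow from $\sigma_\alpha\sigma_{\beta''}z=\sigma_\gamma z$. By Lemma 5.1, the case $i=1,2$ applies to the variables of $z$, and gives $\sigma_\alpha\sigma_{\beta''}z=\sigma_{\gamma+\alpha'}z$. It remains to show that
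$$\sigma_{\gamma+\alpha'}z=\sigma_\gamma z.$$
Here $\gamma,\alpha'\in A[N]$ and $\pi\alpha'=0$.

For $g\in S\cap Q^{j'}$ we have
$$\sigma_{\gamma+\alpha'}(gx_j)-\sigma_\gamma(gx_j)=\sigma_\gamma\sigma_gc_j(\alpha').$$
If $g\in\bar H$, this follows from (5.2) and (5.3), because $g$ commutes with $\pi$ and acts trivially on the $j$-th factor of $A$. If $g\in A_1$, the left side is $\sigma_{g+\pi\gamma}c_j(\alpha')$ by (5.2), and we apply (5.3) and (5.5).

Hence $\sigma_{\gamma+\alpha'}z-\sigma_\gamma z=\sigma_\gamma\delta(\alpha')$, where $\delta=\sigma_gc_j$ for (T1) and $\delta=c_{j'}-\sigma_gc_j$ for (T2). The map $\delta$ is $\Lambda$-linear, and it kills $B_0$ and every $\theta^mv$. It also kills every $\theta^mw$: for (T1) because $\theta^mw=u_{j'}(m)$, and for (T2) because $f$ solves the recursion (4.1). By (5.1), $\delta(\alpha')=0$. This completes the induction.

We collect what has been proved.

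**Proposition 5.3 (The action of $H$).** *The group $H$ acts faithfully on $K$ by field automorphisms, with the following properties.*

1. *$Q$ preserves $K_0$, and $B_1$ fixes $K_1$ pointwise.*
2. *$u_j(m)$ sends $x_j$ to $x_j+f(m)$ and fixes $x_{j'}$.*
3. *For each test $i$, the elements $\theta$ and $w$ fix $x_i$, and $v$ sends $x_i$ to $x_i+z$. The term $gx_j$ in $z$ is the translate of $x_j$ by $g$.*

*Proof.* Steps 2 and 4 give an action of $H=A\rtimes\bar H$. Properties (1)–(3) follow from Step 2 and formula (5.2).

Suppose $g\sigma_a=\mathrm{Id}$, with $g\in\bar H$ and $a\in A$. By Step 2, the image of $[t^{-n},0]_1$ depends on the variable $[gt^{-n},\pi t^na]_1$. So $g=1$ and $\pi t^na=0$ for all $n$. Since $t^na\in A_1$ for large $n$, we get $a=0$. ∎

## 6. Finding the relations

We first treat addition and multiplication separately, and then impose the distributive law.

### 6.1. The module relations

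**Proposition 6.1.** *The group $M(K)\rtimes H$ is finitely presented.*

*Proof.* This group is the ascending HNN extension of $E_0=M(K_0)\rtimes Q$ under conjugation by $t$, whose image is $E_1=M(K_1)\rtimes\phi(Q)$. By Lemma 2.1 it suffices to factor the inclusion $E_1\to E_0$ through a finitely presented group.

Let $P$ be generated by $Q$ and one letter $\tilde x_i$ for each type, subject to three relations for each test $i$:
$$[\theta,\tilde x_i]=1,\qquad[w,\tilde x_i]=1,\qquad[v,\tilde x_i]=\tilde z.$$
Here $\tilde z$ is the word ${}^g\tilde x_j$ for (T1), and $({}^g\tilde x_j)^{-1}\tilde x_{j'}$ for (T2). The group $P$ is finitely presented by Proposition 3.2. By Proposition 5.3 there is a homomorphism $P\to E_0$ which is the identity on $Q$ and sends $\tilde x_i$ to $x_i$.

For each test, the conjugate $w_n={}^{\theta^n}w$ commutes with $\tilde x_i$. It commutes with $v$ because $A_0$ is abelian. Hence **$w_n$ commutes with $\tilde z$ for every $n$.**

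For (T1) this says that ${}^g\tilde x_j$ commutes with every $u_{j'}(n)$, whenever $g\in S\cap Q^{j'}$. For (T2) it gives $[w_n,{}^g\tilde x_j]=[w_n,\tilde x_{j'}]$. Put $F_j(m)=[u_j(m),\tilde x_j]$. Using (T1), and the fact that $g$ commutes with $Q^j$, we can rewrite the last equation as
$${}^gF_j(kn+l)=\Bigl[\ \prod_{l'\in I}u_{j'}(k'n+l'),\ \tilde x_{j'}\Bigr]. \tag{6.1}$$

The recursion $f(n)=f(n)$ yields $F_1=F_2$. Call this sequence $F$. Since $F_j(m)$ commutes with all $u_{j'}(n)$, each $F(m)$ commutes with all $u_1(n)$ and all $u_2(n)$. The identity $[ab,x]={}^a[b,x]\,[a,x]$ now shows that the right side of (6.1) equals $\prod_{l'}F(k'n+l')$, in either order.

So $F$ solves $\Sigma$ in $P$, with $S$ acting by conjugation. By Proposition 4.1(2), $F\kappa$ satisfies $D=D^*$. Define
$$\iota\colon M(K_1)\to P,\qquad\iota(\nu(m))=F(\kappa(m)).$$
Since $(1,0,0,0)\in D^*$, we have $F(\kappa(0))=1$. If $\nu(m)=\nu(m')$ then $(1,m,m',0)\in D^*$, so $\iota$ is well defined. The other members of $D^*$ show that $\iota$ is a homomorphism and is equivariant under $S$, hence under $\phi(Q)$.

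Thus $\iota$ extends to a homomorphism $E_1\to P$. The map $P\to E_0$ sends $F(\kappa(m))$ to $f(\kappa(m))=\nu(m)$, so the composite is the inclusion. ∎

### 6.2. Proof of Theorem 1.2

The groups $K\rtimes H$ and $K^*\rtimes H$ are retracts of $M(K)\rtimes H$, so they are finitely presented. So is their amalgamated product over $H$, which maps onto $G$.

In a quotient of this amalgam, call a pair $(\lambda,\mu)\in K^*\times K$ *good* if conjugation by the multiplicative element $\lambda$ sends the additive element $\mu$ to $\lambda\mu$. Three rules hold.

* The set of good pairs is $H$-invariant.
* For fixed $\lambda$, the $\mu$ with $(\lambda,\mu)$ good form an additive subgroup.
* If $(\lambda,1)$, $(\mu,1)$ and $(\lambda,\mu)$ are good, then so is $(\mu,\lambda)$, because $K^*$ is abelian.

Put $y_j=x_j^+$ and $\xi=x_1^\times$. Let $\widetilde G$ be the quotient of the amalgam by the three relations saying that $(y_1,y_2)$, $(y_1,1)$ and $(\xi,1)$ are good. It is finitely presented and maps onto $G$.

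Apply the elements $u_1(m)$ and $u_2(n)$. Since $f$ is onto, the pairs $(y_1+\lambda,\ y_2+\mu)$ and $(y_1+\lambda,\ 1)$ are good for all $\lambda,\mu\in K_1$. By subtraction, $(y_1+\lambda,\ \mu)$ is good. If $\mu$ also lies in the orbit $H\xi$, the third rule shows that $(\mu,\ y_1+\lambda)$ is good for all $\lambda\in K_1$. Subtracting again, $(\mu,\lambda)$ is good.

A power of $t$ moves any pair into $K_1\times K_1$, so every pair in $H\xi\times K$ is good. The orbit $H\xi$ generates $K^*$, because the quotients $u_1(m)(\xi)/\xi$ exhaust $K_1^*$. Hence all pairs are good, and $\widetilde G=G$.

The group $G$ is $2$-transitive on $K$ and solvable of derived length at most $6$. The stabilizer of $0$ is $K^*\rtimes H$. The stabilizer of both $0$ and $1$ is $H$, so the action is faithful. ∎

## 7. Quasi-isometries

For a group $W$, let $W\wr_KG=\bigl(\bigoplus_KW\bigr)\rtimes G$. Identify $W$ with the summand at $0$. Part (1) below is a special case of Cornulier's criterion [Cor], and part (2) is Dyubina's observation [Dy].

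**Lemma 7.1 (Wreath products).** *Let $W,W'$ be finitely presented groups.*

1. *$W\wr_KG$ is finitely presented.*
2. *If $W,W'$ are bilipschitz equivalent, or have isomorphic Cayley graphs, then the same is true of $W\wr_KG$ and $W'\wr_KG$.*
3. *Every finite-index subgroup of $W\wr_KG$ contains a copy of $[W,W]$.*

*Proof.* (1) Let $G_0$ be the stabilizer of $0$, and let $\gamma\in G$ be translation by $1$. Imposing $[W,G_0]=1$ on $W*G$ gives the semidirect product of $G$ with a free product of copies of $W$ indexed by $K$. By $2$-transitivity, the further relations $[W,{}^\gamma W]=1$ make all distinct copies commute. Since $W$ and $G_0$ are finitely generated, finitely many relations suffice.

(2) Write elements as pairs $(\omega,g)$, with $\omega\colon K\to W$ finitely supported. Right multiplication by a generator of $G$ changes only $g$. Right multiplication by a generator of $W$ changes only $\omega(g(0))$, moving it along an edge of the Cayley graph of $W$. Given an equivalence $\psi\colon W\to W'$, translate it so that $\psi(1)=1$. Then $(\omega,g)\mapsto(\psi\circ\omega,g)$ is an equivalence of the same kind.

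(3) In any finite quotient, two of the infinitely many commuting copies of $W$ have the same image. That image is abelian, so the kernel contains a copy of $[W,W]$. ∎

**Proof of Theorem 1.1.** Take $\Gamma=(\mathbf Z/60)\wr_KG$ and $\Gamma'=\mathrm{Alt}(5)\wr_KG$. The complete graph on $60$ vertices is a Cayley graph of both finite groups. By Lemma 7.1, $\Gamma$ and $\Gamma'$ are finitely presented and have isomorphic Cayley graphs. The group $\Gamma$ is solvable of derived length at most $7$, while every finite-index subgroup of $\Gamma'$ contains $\mathrm{Alt}(5)$. ∎

**Proof of Theorem 1.3.** The group is $\mathbf Z^5\wr_KG$. Any group $W$ containing $\mathbf Z^5$ with finite index $k$ is bilipschitz equivalent to $\mathbf Z^5\times\{1,\dots,k\}$, and hence to $\mathbf Z^5$. So $W\wr_KG$ is finitely presented and quasi-isometric to $\mathbf Z^5\wr_KG$.

For (1), let $W$ be the product of $\mathbf Z^5$ with a finite solvable group of derived length $n+2$, and apply Lemma 7.1(3).

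For (2), let $W=\mathbf Z^5\rtimes\mathrm{Alt}(5)$, with the permutation action. By Lemma 7.1(3), $W\wr_KG$ is not virtually solvable. Its torsion-free normal subgroup $\bigoplus_K\mathbf Z^5$ is its own centralizer, since $G$ and $\mathrm{Alt}(5)$ act faithfully. A normal torsion subgroup meets this subgroup trivially, so it centralizes it, and is therefore trivial. ∎

## 8. Questions

The additive group $K$ is an infinite minimal normal subgroup of $G$, so none of our examples is residually finite.

**Question 8.1.** Is a finitely generated group quasi-isometric to a finitely presented solvable *linear* group virtually solvable? What if the latter group is metabelian?

Double transitivity is what gives a finite presentation in Lemma 7.1, and the argument says nothing about higher finiteness properties.

**Question 8.2.** For which $n\ge3$ does Theorem 1.1 hold with groups of type $F_n$?
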